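\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\tna}{\widetilde\nabla}
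\newcommand{\II}{\mathrm{II}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\symb}{\operatorname{symb}}

\title[Prolongation on generic backgrounds]{Prolongation of overdetermined
PDE's on generic backgrounds: first BGG operators and isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the outcome of prolongation for overdetermined linear systems
attached to a generic geometric structure. On a generic projective, conformal,
Grassmannian or other $|1|$-graded geometry, every first BGG operator with
nontrivial irreducible coefficients has a differential left inverse, and hence
no nonzero local solution. We prove the same for the stress equation of a
generic immersion $M^n\to\R^q$, precisely when $q>n(n+1)/2$. This settles
Gromov's problem on the infinitesimal invertibility of the metric inducing
operator in the optimal range. It follows that a generic smooth Riemannian
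metric embeds locally isometrically into $\R^{n(n+1)/2+1}$.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the obstructions produced by prolonging an overdetermined
linear system of geometric origin. Once the system is expressed by a covariant
derivative, every solution is annihilated by the curvature and by all its
derivatives. One would like to know how much survives these conditions.
Explicit formulae are long already for small tractor bundles \cite{hsss2}, so
they cannot answer this question for all equations at once.

We give the answer for generic structures, without computing any curvature. It
covers all natural systems of finite type, and in particular all first
Bernstein--Gelfand--Gelfand (BGG) equations of $|1|$-graded geometries. The
method also applies to a system which in general is not of finite type, the
adjoint of the linearized isometric immersion equation.

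Throughout, $M$ is a smooth manifold of dimension $n\ge2$, not necessarily
compact, and spaces of sections carry the Whitney $C^\infty$ topology.

\subsection{First BGG operators}
Let $\g=\g_{-1}\oplus\g_0\oplus\g_1$ be a $|1|$-graded real simple Lie algebra
other than $\mathfrak{sl}(2,\R)$ and $\mathfrak{sl}(2,\C)$, let
$G_0\subset P\subset G$ be corresponding groups, and let $n=\dim\g_{-1}$. Fix a
principal $G_0$-bundle over $M$. A \emph{background} is a pair
$u=(\theta,\gamma)$ of a soldering form and a principal connection on this
bundle. It determines a normal parabolic geometry of type $(G,P)$. Every such
geometry arises in this way, through the choice of a Weyl structure \cite{CS}.

A finite dimensional $G$-module $\V$ gives a tractor bundle $V$, a projection
$\Pi_0:V\to H_0$, splitting operators $L_0$, $L_1$, and the first BGG operator
$D_0:\Gamma(H_0)\to\Gamma(H_1)$, see \cite{CSS,CD}. Hammerl, Somberg, Sou\v cek
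and \v Silhan \cite{hsss1,hsss2} constructed a natural \emph{prolongation
covariant derivative} $\tna$ on $V$ with
\begin{equation}\label{square}
\tna\circ L_0=L_1\circ D_0,\qquad \Pi_0\circ L_0=\id .
\end{equation}
The maps $L_0$ and $\Pi_0$ identify $\ker D_0$ with the $\tna$-parallel sections.

\begin{theorem}\label{thmBGG}
Suppose that $\V$ has no nonzero $\g$-invariant vector. There is an integer
$\ell$, independent of $M$, such that the following holds for an open dense set
of backgrounds.
\begin{enumerate}
\item At every point of $M$, the curvature of $\tna$ and its covariant
derivatives of order at most $\ell$ have zero common kernel in $V$.
\item There is a linear differential operator $A$ with smooth coefficients on
all of $M$ such that $A\circ D_0=\id$.
\end{enumerate}
\end{theorem}

There are only countably many $\g$-modules to consider, so we get

\begin{corollary}\label{corBGG}
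For a residual set of backgrounds, no first BGG operator with nontrivial
irreducible coefficients has a nonzero solution on any open subset of $M$.
\end{corollary}

Behind this is a statement about an arbitrary Lie group $H$ acting linearly on
$\R^n$, with backgrounds defined as above. Its terms are made precise in
Section \ref{finite}.

\begin{theorem}\label{thmnat}
Consider a natural linear system of finite type for sections of the bundle
associated to an $H$-module $\E$. For an open dense set of backgrounds, its
solution space on every connected open subset of $M$ has dimension at most
$\dim\E^{\h}$, where $\E^\h$ is the space of $\h$-invariant vectors.
\end{theorem}

Earlier results of this kind treat individual equations. They include those of
Beig, Chru\'sciel and Schoen on Killing and conformal Killing fields \cite{BCS},
of Matveev on geodesically equivalent metrics \cite{Ma}, and of Kruglikov and
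Matveev on Killing tensors \cite{KM}.

\subsection{Isometric immersions}
Put $s_n=n(n+1)/2$. A map $f:M\to\R^q$ induces the tensor
$g_f=\langle df,df\rangle$. With subscripts denoting partial derivatives of $f$
and $\ph$, the linearization of $f\mapsto g_f$ is
$$
(\cL_f\ph)_{ij}=\langle f_i,\ph_j\rangle+\langle f_j,\ph_i\rangle .
$$
On fields tangent to an immersion this is the Killing operator, one of the
projective first BGG operators of \cite[Section 3]{hsss2}. Following Gromov
\cite[2.3.1]{Gr}, we call $f\mapsto g_f$ \emph{infinitesimally invertible} over
an open set $\cA\subset J^r(M,\R^q)$ if, for maps with $r$-jets in $\cA$, the
operator $\cL_f$ has a differential right inverse whose coefficients are smooth
functions on $\cA$, evaluated on $j^rf$.

Nash found such an inverse for free maps, which exist only if $q\ge s_n+n$.
Gromov proved that a generic underdetermined linear operator has a differential
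right inverse \cite[2.3.8]{Gr}. The operators $\cL_f$ are far from generic, and
he raised the problem of inverting them for generic $f$ below the free range,
see also \cite{Gr2}. The best result known to us is due to De Leo \cite{DL}, who
confirmed Gromov's conjecture that this is possible down to about
$q=s_n+n-\sqrt{n/2}$. We obtain the full range.

\begin{theorem}\label{thminv}
If $q\ge s_n+1$, then $f\mapsto g_f$ is infinitesimally invertible over an open
set $\cA\subset J^r(M,\R^q)$, for some $r=r(n,q)$, such that the maps with
$j^rf(M)\subset\cA$ are open and dense in $C^\infty(M,\R^q)$. If $q\le s_n$, it
is not infinitesimally invertible over any nonempty open set.
\end{theorem}

The Nash--Gromov implicit function theorem \cite[2.3.2]{Gr} states that if
$f\mapsto g_f$ is infinitesimally invertible over $\cA$ and $f$ is smooth with
$j^rf(M)\subset\cA$, then every smooth tensor in some neighbourhood of $g_f$ is
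induced by a smooth map to $\R^q$. We use it to deduce

\begin{theorem}\label{thmemb}
For an open dense set of smooth Riemannian metrics on $M$, every point has a
neighbourhood which admits a smooth isometric embedding into $\R^{s_n+1}$.
\end{theorem}

Analytic metrics embed locally into $\R^{s_n}$ by the Janet--Cartan theorem, and
arbitrary smooth metrics embed locally into $\R^{s_n+n}$, see \cite{HH}. Smooth
results in $\R^{s_n}$ under genericity assumptions have, to our knowledge, been
obtained only for $n\le4$, see \cite{BGY,HH}. We do not prove that \emph{every}
smooth metric embeds locally into $\R^{s_n+1}$. The possible exceptions have
infinite codimension, by Proposition \ref{propemb}.

\subsection{The scheme of the proofs}
Both problems are treated by the same steps.
\begin{enumerate}
\item Regard the jets of the background as independent variables, and form the
ideal of all functions of them which annihilate the unknown as a consequence of
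the system.
\item Show that this ideal is not zero. For systems of finite type we show that
the solutions present on a generic background inherit the symmetries of the flat
one. For immersions we differentiate a compatibility identity with respect to
the background.
\item Show that the zero set of the ideal has codimension greater than $n$. A
component of bounded codimension would have characteristic conormals.
\end{enumerate}
The idea of inverting an operator at generic jets, and then treating the
singular locus by a noncharacteristic condition, comes from \cite[2.3.8]{Gr}.
Localized perturbations of the background are also used in \cite{KM}.

\section{Notation and algebraic preliminaries}

\subsection{Jets and systems}\label{jets}
Locally, a background is a smooth map $u$ from an open subset of $\R^n$ to
$\R^m$ with $\Delta(u)\ne0$, for a fixed nonzero polynomial $\Delta$. For
$u=(\theta,\gamma)$ we take $\Delta=\det\theta$, and for $u=f$ we take
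$\Delta=1$. Put
$$
\cP_r=\R[x^i,u^b_\alpha:|\alpha|\le r],\qquad \cO_r=\cP_r[1/\Delta],\qquad
\cO=\bigcup_{r\ge0}\cO_r,
$$
and $\cP_{-1}=\R[x^i]$. We write $\pa_1,\dots,\pa_n$ for the total derivatives on
$\cO$, and $\cD$ for the ring of differential operators generated by them and by
$\cO$. For an ideal $\fa\subset\cO$ we put $\fa_r=\fa\cap\cO_r$ and denote by
$Z(\fa_r)$ its real zero set in the space $J^r$ of $r$-jets of backgrounds.

A \emph{system} in $p$ unknowns is a left submodule $\cN\subset\cD^p$, whose
elements we view as rows. Let $\si$ be the column formed by the standard
generators of $\cM=\cD^p/\cN$, so that $R\si=0$ for $R\in\cN$. The
\emph{obstruction ideal} of the system is
$$
\fa=\{a\in\cO: a\si=0\}.
$$
If $\cN$ is generated by the rows of an operator $S$, then $a\in\fa$ means that
$A\circ S=a\,\id$ for some matrix $A$ over $\cD$. Choose such matrices $A_\nu$
for finitely many generators $a_\nu$ of $\fa_r$. Then
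\begin{equation}\label{inverse}
\Bigl(\sum_\nu a_\nu^2\Bigr)^{-1}\sum_\nu a_\nu A_\nu
\end{equation}
is a left inverse of $S$. Its coefficients are smooth functions of a finite jet
wherever the $r$-jet lies outside $Z(\fa_r)$. Left inverses obtained in different
charts can be patched by multiplying them on the left by a partition of unity,
either on $M$ or on an open set of jets.

We shall use Thom's transversality theorem in the following form. If $\cA$ is an
open set of $r$-jets over $M$ whose complement is locally contained in a
semialgebraic set of codimension greater than $n$, then the sections with all
their $r$-jets in $\cA$ form an open dense set.

\subsection{Exceptional jets}
Let $\fa\ne0$ be the obstruction ideal of a system $\cN$. Let $\fz\subset\cO$ be
a finitely generated ideal, describing jets which we want to treat separately.
For $r$ so large that $\fz$ is generated by $\fz_r$, let $c_r$ be the least
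height of a prime of $\cO_r$ which contains $\fa_r$ but not $\fz_r$. We put
$c_r=\infty$ if there is no such prime. Thus $Z(\fa_r)\setminus Z(\fz_r)$ has
codimension at least $c_r$. Contraction from $\cO_{r+1}$ to $\cO_r$ does not
increase heights, so $c_r$ is nondecreasing. We examine what happens if it is
bounded.

In that case $c_r=c$ for large $r$. The primes realizing this height are minimal
over $\fa_r$, so they form a finite nonempty set $T_r$. If $\fq'\in T_{r+1}$, then
its contraction lies in $T_r$. The extension of this contraction is a prime of
height $c$ contained in $\fq'$, and so equals $\fq'$. Hence $T_{r+1}$ injects into
$T_r$, and these injections are eventually bijective. We obtain a finitely
generated prime $\fq\subset\cO$ which is minimal over $\fa$ and does not contain
$\fz$. It is nonzero because $\fa$ is.

Let $\rho\ge-1$ be the least integer such that $\fq$ is generated by
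$\fq\cap\cP_\rho$. If $\rho=-1$, take a nonzero $a\in\fq\cap\cP_{-1}$ of least
degree. Then some $\pa_ia$ is not in $\fq$. Suppose $\rho\ge0$. In characteristic
zero, an ideal of a polynomial ring which is stable under all partial
derivatives is generated by elements of the coefficient ring. By minimality of
$\rho$ there is therefore $a\in\fq\cap\cP_\rho$ such that one of the polynomials
$$
a_b(\eta)=\sum_{|\alpha|=\rho}\frac{\pa a}{\pa u^b_\alpha}\,\eta^\alpha
$$
is nonzero over the fraction field $k$ of $\cP_\rho/(\fq\cap\cP_\rho)$. The total
derivative $\pa_ia$ is an affine function of the jets of order $\rho+1$. The
coefficients of its linear part are those of the polynomials $\eta_ia_b(\eta)$.
These $n$ linear parts are linearly independent over $k$. The jets of order
$\rho+1$ remain independent variables modulo $\fq$, so $\pa_1a,\dots,\pa_na$ are
algebraically independent over $k$.

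We claim that the covector $da=(\pa_1a,\dots,\pa_na)$ is characteristic modulo
$\fq$. The total derivatives extend to the localizations $\cO_\fq$ and $\cM_\fq$.
We have $\si\neq0$ in $\cM_\fq$, since $\fa\subset\fq$. As $\fq$ is minimal over
$\fa$, there is a least $N\ge1$ with $a^N\si=0$ in $\cM_\fq$. Let $R\in\cN$ have
order $l$. Put $R^{(0)}=R$ and $R^{(j+1)}=[a,R^{(j)}]$, so that
$R^{(l)}=(-1)^l\,l!\,\symb(R)(da)$ and $R^{(l+1)}=0$. Then
$$
0=a^{N+l-1}R\si=\sum_{j=0}^{l}\binom{N+l-1}{j}R^{(j)}a^{N+l-1-j}\si .
$$
Only the term $j=l$ can be nonzero. Hence $\symb(R)(da)\,a^{N-1}\si=0$. If $p$
such rows formed an invertible matrix over $\cO_\fq$, we would get
$a^{N-1}\si=0$, contrary to the choice of $N$. We have proved

\begin{proposition}\label{propprime}
Suppose that $\fa\ne0$ and that $c_r$ does not tend to infinity. Then there are a
prime $\fq\supset\fa$ not containing $\fz$, an integer $\rho\ge-1$ and an element
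$a\in\fq$ with the following properties.
\begin{enumerate}
\item The ideal $\fq$ is generated by $\fq\cap\cP_\rho$.
\item The covector $da$ is nonzero modulo $\fq$. If $\rho\ge0$, its components
are algebraically independent over $\cP_\rho/(\fq\cap\cP_\rho)$.
\item For any $R_1,\dots,R_p\in\cN$, the determinant of the matrix with rows
$\symb(R_j)(da)$ lies in $\fq$. \qed
\end{enumerate}
\end{proposition}

\section{Natural systems of finite type}\label{finite}

Let $H$ and $\E$ be as in Theorem \ref{thmnat}. A system for an $\E$-valued
function $\si$, with coefficients in $\cO$, is \emph{natural} if every local
automorphism $\psi$ of the principal bundle $\R^n\times H$ takes solutions $\si$
over a background $u$ to solutions $\psi^*\si$ over $\psi^*u$. Such a system makes
sense on any manifold with a background. It is \emph{of finite type} if linear
differential operators with coefficients in $\cO$ give, for every background,
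mutually inverse maps between its local solutions and those of a closed system
\begin{equation}\label{closed}
\pa_i\tau+B_i\tau=0,\qquad C\tau=0 .
\end{equation}
Here $\tau$ takes values in some $\R^p$, and $B_i$, $C$ are matrices over $\cO$.

\subsection{The generic number of solutions}\label{number}
Let $\cR\subset\cO^p$ be the smallest $\cO$-module which contains the rows of $C$
and of the curvature $\pa_iB_j-\pa_jB_i+[B_i,B_j]$, and which is stable under the
maps $w\mapsto\pa_iw-wB_i$. It is generated by the rows of $C$, of the curvature,
and of all their covariant derivatives. Each equation $w\tau=0$ with $w\in\cR$ is
a differential consequence of \eqref{closed}.

Let $p-e$ be the rank of $\cR$ over the fraction field of $\cO$. Let $\fb\ne0$ be
the ideal generated by the components of all products
$w_1\wedge\dots\wedge w_{p-e}$ with $w_j\in\cR$. For a background $u$ and a point
$x$, denote by $F(u,x)\subset\R^p$ the common kernel of $\cR$, evaluated at the
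infinite jet of $u$ at $x$. Then $\dim F(u,x)\ge e$, with equality if some element
of $\fb$ is nonzero at this jet. On a connected open set containing $x$, the map
$\tau\mapsto\tau(x)$ embeds the solution space into $F(u,x)$.

The ideal $\fb$ is stable under total derivatives. To see this, write
$\pa_iw_j=(\pa_iw_j-w_jB_i)+w_jB_i$ in the Leibniz rule. The first summands lie in
$\cR$, and the second ones together give the action of $B_i$ on
$w_1\wedge\dots\wedge w_{p-e}$. It follows that $\fb$ is the obstruction ideal of
the scalar system generated by $\pa_1,\dots,\pa_n$ and $\fb$, whose module is
$\cO/\fb$. For this system, with $\fz=\cO$, property (3) of Proposition
\ref{propprime} gives $\pa_ia\in\fq$ for all $i$, which contradicts (2). Thus the
codimension of $Z(\fb_r)$ tends to infinity.

Next we show that every background $u$ defined near a closed ball $U$ has at
least $e$ independent solutions on $U$. Suppose first that $u$ is polynomial, and
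let $x$ be the centre of $U$. The holonomy algebra of an analytic connection is
spanned by the values at one point of the curvature and its covariant derivatives
\cite[Chapter II, Section 10]{KN}. So each vector in $F(u,x)$ extends to a
parallel section $\tau$ on $U$. The analytic function $C\tau$ vanishes to infinite
order at $x$, hence identically. For a general $u$, choose polynomial backgrounds
converging to $u$ in $C^\infty(U)$, and an $e$-dimensional space of initial values
of solutions for each of them. A subsequence of these spaces converges. By the
continuous dependence of parallel transport on the connection, the limit consists
of initial values of solutions over $u$.

\begin{proposition}\label{prope}
Every background has at least $e$ independent solutions on each closed ball in
its domain. For large $r$ the set $Z(\fb_r)$ has codimension greater than $n$, and
$\dim F(u,x)=e$ whenever $j^r_xu\notin Z(\fb_r)$. \qed
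\end{proposition}

\subsection{Invariance of the generic solutions}
We now use naturality to bound $e$. Let $U$ be a closed ball centred at $0$, and
let $u_0=(dx,0)$ be the flat background. Since $\fb\neq0$, a small perturbation of
$u_0$ near a suitable interior point $x_0\ne0$ gives a background $u$ with
$\dim F(u,x_0)=e$. We arrange that $u=u_0$ on a smaller closed ball $U_1$ centred
at $0$ and not containing $x_0$.

Put $F=F(u,x_0)$. Let $w$ be any background which equals $u$ outside $U_1$. By
Proposition \ref{prope}, evaluation at $x_0$ is an isomorphism from its space of
solutions of \eqref{closed} on $U$ onto $F$. Fix $v\in F$, and let $\si_w$ be the
corresponding solution of the original system over $w$. Uniqueness of parallel
transport gives
\begin{equation}\label{local}
w=w'\text{ on a connected open set }W\ni x_0
\quad\Longrightarrow\quad \si_w=\si_{w'}\text{ on }W .
\end{equation}

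The Lie algebra $\R^n\rtimes\h$ acts on $\R^n\times H$ by infinitesimal
automorphisms preserving $u_0$. Multiply one of them by a function which is
supported in the interior of $U_1$ and equals $1$ near $0$. Let $\psi_t$ be the
flow of the resulting infinitesimal bundle automorphism, and put
$u_t=\psi_t^*u$. There is a small open ball $U_2$ centred at $0$ such that, for
small $t$, we have $u_t=u$ both on $U_2$ and outside $U_1$.

As $n\ge2$, we can choose two disjoint radial segments $I_0$, $I_1$ joining
$\pa U_2$ to $\pa U_1$. Take a smooth function $\chi$ which is $0$ near $I_0$ and
$1$ near $I_1$. For small $t$,
$$
w=u+\chi\,(u_t-u)
$$
is a background. It agrees with $u$ on the union of $U\setminus U_1$, a
neighbourhood of $I_0$, and $U_2$. It agrees with $u_t$ on the analogous union for
$I_1$. Both unions are connected, so \eqref{local} yields
$\si_u=\si_w=\si_{u_t}$ on $U_2$.

On the other hand, $\psi_t^*\si_u$ is a solution over $u_t$ which agrees with
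$\si_{u_t}$ near $x_0$, and hence everywhere. Therefore $\psi_t^*\si_u=\si_u$ on
$U_2$. Thus the germ of $\si_u$ at $0$ is invariant under $\R^n\rtimes\h$. Invariance
under translations makes it constant, and invariance under $\h$ puts its value in
$\E^\h$. This germ determines $v$, so we obtain

\begin{proposition}\label{propinv}
For a natural system of finite type, $e\le\dim\E^\h$. \qed
\end{proposition}

Theorem \ref{thmnat} follows from Propositions \ref{prope} and \ref{propinv} by
transversality. For $\cA$ one takes the union, over all charts and local
trivializations, of the complements of $Z(\fb_r)$.

\section{Projective, conformal and Grassmannian geometry}

\subsection{The prolongation covariant derivative}
We take $H=G_0$ and check that $D_0\si=0$ is a natural system of finite type. The
normal Cartan connection is obtained from $(\theta,\gamma)$ in two steps
\cite{CS}. One corrects $\gamma$ by a fixed linear expression in its torsion, and
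then adds the Rho tensor, a fixed linear expression in the curvature of the
corrected connection. The operators $L_0$, $L_1$, $D_0$ and $\tna$ are obtained
from it by finitely many differentiations, compositions and $G_0$-equivariant
linear maps with constant coefficients in the frame dual to $\theta$, see
\cite{CD} and \cite[Section 1]{hsss2}. Hence they are natural and their
coefficients lie in $\cO$. The equation $\tna\tau=0$ is the required closed
system, with $C=0$.

The module inducing $H_0$ is $\E=\V/\g_1\V$. On a nontrivial irreducible summand
of $\V$, the grading element of $\g$ acts by a nonzero trace-free operator which
is diagonalizable over $\R$. Its lowest eigenvalue is therefore negative. The
quotient of this summand by the action of $\g_1$ is isomorphic to the lowest
eigenspace. Under the hypothesis of Theorem \ref{thmBGG} we thus have
$\E^{\g_0}=0$, and $e=0$ by Proposition \ref{propinv}.

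Choose $r$ as in Proposition \ref{prope}. Finitely many generators of $\fb_r$
involve only finitely many derivatives of the curvature, say those of order at
most $\ell$. Outside $Z(\fb_r)$ these have zero common kernel, and transversality
gives part (1) of Theorem \ref{thmBGG}. Since $e=0$, Cramer's rule shows that
$\fb$ is contained in the obstruction ideal of $\tna$. So \eqref{inverse} and a
partition of unity give a differential operator $A'$ on $M$ with
$A'\circ\tna=\id$. By \eqref{square}, $A=\Pi_0\circ A'\circ L_1$ satisfies
$A\circ D_0=\id$. This completes the proof of Theorem \ref{thmBGG}. The same
identity solves the inhomogeneous equation.

\begin{proposition}\label{propcompat}
On a background as in Theorem \ref{thmBGG}, the equation $D_0\si=\omega$ is
solvable on an open subset of $M$ if and only if $\omega=D_0A\omega$ there. The
unique solution is $\si=A\omega$. \qed
\end{proposition}

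For the conformal-to-Einstein operator, compatibility complexes on curved
backgrounds are studied by Khavkine and \v Silhan \cite{KS}.

\subsection{Examples}

\begin{example}
Corollary \ref{corBGG} applies to the first BGG equations on general projective,
conformal and almost Grassmannian structures which are prolonged in
\cite{hsss2}. For instance, a generic conformal structure of any signature in
dimension $n\ge3$ has no nonzero local almost Einstein scales, twistor spinors,
conformal Killing forms of degree $1,\dots,n-1$, or trace-free conformal Killing
tensors of positive rank. In the last case the formal adjoint $D_0^*$ is the
divergence. The differential operator $\id-A^*D_0^*$ is a projection onto its
kernel, and so parametrizes all transverse traceless symmetric tensors of a given
rank at least two.
\end{example}

\begin{example}
Take $H$ to be an orthogonal group of any signature, and apply a projective first
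BGG operator to the Levi-Civita connection. The space of $\h$-invariants in
$S^d\R^{n*}$ has dimension one for even $d$ and is zero for odd $d$. By Theorem
\ref{thmnat}, the only local Killing tensors of a generic metric are the constant
multiples of its symmetric powers. This recovers the generic nonexistence theorem
of \cite{KM}. In the same way, the metrizability equation of a generic metric has
only the solutions proportional to the metric, compare \cite{Ma}.
\end{example}

\begin{remark}
The proof needs backgrounds that can be cut off freely. It makes no claim about
structures constrained by differential equations, such as half-flat conformal
structures or torsion-free Grassmannian structures.
\end{remark}

\section{Euclidean submanifolds}

\subsection{The stress equation}
Now the background is a map $f$ to $\R^q$. The formal adjoint of $\cL_f$ is
$-2S$, where $S$ acts on symmetric tensor densities $h^{ij}$ by
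\begin{equation}\label{stress}
S^bh=\pa_i(f^b_jh^{ij}),\qquad b=1,\dots,q .
\end{equation}
Taking adjoints exchanges left inverses of $S$ and right inverses of $\cL_f$, up
to a constant factor. We apply Section \ref{jets} to this system of $q$ equations
in $s_n$ unknowns, and write $\fa$ for its obstruction ideal.

Besides the rows \eqref{stress}, the system contains the components of the
equation of order zero
$$
f_1\wedge\dots\wedge f_n\wedge Sh=f_1\wedge\dots\wedge f_n\wedge f_{ij}\,h^{ij}=0 .
$$
The symbols of all these rows form a matrix $\Sigma(\xi)$ over $\cP_2[\xi]$,
$$
\Sigma(\xi)h=\bigl(f_j\,h^{ij}\xi_i,\ \
f_1\wedge\dots\wedge f_n\wedge f_{ij}\,h^{ij}\bigr).
$$
Let $\fz$ be generated by the coefficients of its $s_n\times s_n$ minors, viewed as
polynomials in $\xi$. We call a real or complex jet \emph{ordinary} if $\fz$ does
not vanish at it, that is, if $\Sigma(\xi)$ is injective for generic $\xi$.

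If $df$ has rank less than $n$, the second component of $\Sigma(\xi)$ vanishes and
the jet is not ordinary. If the rank is $n$, let $\II_{ij}$ be the class of
$f_{ij}$ modulo $f_1,\dots,f_n$. The tensors with $h^{ij}\xi_i=0$ are those of
$S^2(\ker\xi)$. So the jet is ordinary exactly when the second fundamental form
$\II$ is injective on $S^2Y$ for some hyperplane $Y$.

Suppose $q=s_n$. Ordinary jets are then dense. Near such a jet, $\ker\II$ is a
bundle of rank $n$, and $Sh=0$ says that $h$ is a section of this bundle with
$\nabla_ih^{ij}=0$. This is a determined first order system with a
noncharacteristic direction. For polynomial $f$ it has nonzero local solutions by
the Cauchy--Kovalevskaya theorem. Hence $S$ has no left inverse over any nonempty
open set of jets. The case $q<s_n$ follows by appending generic components to
$f$. This proves the last statement of Theorem \ref{thminv}. From now on we
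assume $q>s_n$.

\subsection{The generic jet}
We shall show that $\fa\ne0$. Let $K$ be the fraction field of $\cO$, and put
$\cM_K=K\otimes_\cO\cM$. There are $q\binom{n+l}{n}$ rows $\pa^\alpha S^b$ with
$|\alpha|\le l$. They lie in a $K$-vector space of dimension
$s_n\binom{n+l+1}{n}$. Since $q>s_n$, they are linearly dependent for large $l$.
So there are scalar differential operators $Q_b$ with coefficients in $K$, not all
zero, such that
\begin{equation}\label{syzygy}
\sum_{b=1}^q Q_b\circ S^b=0 .
\end{equation}
We may assume that $Q_1\ne0$.

For a polynomial $\ph\in\R[x]$, consider the derivation
$$
\delta_\ph=\sum_\alpha(\pa^\alpha\ph)\frac{\pa}{\pa f^1_\alpha}
$$
of $K$. It commutes with the total derivatives. Acting on coefficients, it
therefore satisfies the Leibniz rule for compositions of operators. We have
$\delta_\ph S^b=0$ for $b\ne1$, and $(\delta_\ph S^1)h=\pa_i(\ph_jh^{ij})$. Apply
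$\delta_\ph$ to \eqref{syzygy}, and let the result act on the generators $h^{ij}$ of
$\cM_K$. The terms $(\delta_\ph Q_b)S^bh$ vanish, and what remains is
\begin{equation}\label{varied}
Q_1\,\pa_i(\ph_jh^{ij})=0\quad\text{in }\cM_K,\qquad\text{for all }\ph\in\R[x].
\end{equation}

The left side is a finite sum $\sum_\beta(\pa^\beta\ph)\,m_\beta$, where the
elements $m_\beta\in\cM_K$ do not depend on $\ph$. Inserting monomials of
increasing degree for $\ph$ shows that all $m_\beta$ vanish. The terms of highest
order in $\ph$ give
$$
\symb(Q_1)(\eta)\cdot\eta_i\eta_jh^{ij}=0\quad\text{in }\cM_K[\eta].
$$
Since $\cM_K$ is a vector space over $K$, the $K[\eta]$-module $\cM_K[\eta]$ is
free. The first factor is a nonzero polynomial, so $\eta_i\eta_jh^{ij}=0$. By
symmetry, all $h^{ij}$ vanish in $\cM_K$. Clearing denominators, we arrive at

\begin{proposition}\label{propgeneric}
If $q>s_n$, the obstruction ideal of the stress equation is not zero. \qed
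\end{proposition}

\subsection{Exceptional jets}
We first show that $c_r\to\infty$ for the ideals $\fa$ and $\fz$. Otherwise, let
$\fq$, $\rho$ and $a$ be given by Proposition \ref{propprime}.

Suppose $\rho\ge2$. As $\fq$ does not contain $\fz$, some $s_n\times s_n$ minor of
$\Sigma(\xi)$ is a nonzero polynomial over $\cP_\rho/(\fq\cap\cP_\rho)$. By (2), its
value at $\xi=da$ is not in $\fq$. This contradicts (3).

Suppose $\rho\le1$. Some complex zero of $\fq$ is ordinary, so its $1$-jet has
rank $n$. By (1), the ideal $\fa$ vanishes at all complex jets over this $1$-jet.
The translations of $\R^n$ and the affine transformations of $\R^q$ preserve the
system \eqref{stress}, and hence $\fa$. The complexification of this group then
preserves the complex zero set of $\fa$. It is transitive on the complex $1$-jets
of rank $n$, which are dense. So $\fa=0$, contrary to Proposition
\ref{propgeneric}.

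It remains to estimate the codimension of the jets which are not ordinary. We work
over $\C$. The jets of rank less than $n$ have codimension $q-n+1$. This exceeds
$n$ because $s_n+1\ge2n$. Over a $1$-jet of rank $n$, the form $\II$ is an arbitrary
linear map $S^2\C^n\to\C^N$, where $N=q-n\ge s_{n-1}+1$.

Assume that $\II$ is not ordinary. Then the variety of pairs $([h],Y)$ with
$0\ne h\in\ker\II\cap S^2Y$ maps onto the space of hyperplanes $Y$. Hence, for some
$t$ with $1\le t\le n-1$, its part where $h$ has rank $t$ has an irreducible
component $I$ which dominates the space of hyperplanes. In particular
$\dim I\ge n-1$. A tensor of rank $t$ lies in $S^2Y$ for a family of hyperplanes of
dimension $n-1-t$. So the points $[h]$ occurring in $I$ form a set of dimension at
least $t$, and the tensors $h$ span a space of dimension at least $t+1$. A generic
point of $I^{t+1}$ thus gives linearly independent tensors. It follows that a dense
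set of tuples $(Y_0,\dots,Y_t)$ has the property
\begin{equation}\label{tuples}
\text{there are linearly independent }h_i\in\ker\II\cap S^2Y_i
\text{ of rank }t,\quad 0\le i\le t .
\end{equation}

Now fix the tuple and let $\II$ vary. Each $[h_i]$ runs through a variety of
dimension $s_{n-1}-s_{n-1-t}-1$. For given independent $h_i$, the equations
$\II(h_i)=0$ are $(t+1)N$ independent linear conditions. The forms satisfying
\eqref{tuples} therefore have codimension at least
$$
(t+1)(N-s_{n-1}+s_{n-1-t}+1)\ \ge\ (t+1)(n+1-t)\ \ge\ 2n .
$$
So the constructible set of all $(\II,Y_0,\dots,Y_t)$ satisfying \eqref{tuples} has
codimension at least $2n$. The same then holds for the set of those $\II$ over
which its fibre is dense. Taking the union over $t$, we obtain

\begin{proposition}\label{propcodim}
Let $q>s_n$. Then $Z(\fz_r)$ has codimension greater than $n$ for $r\ge2$, and the
codimension of $Z(\fa_r)\setminus Z(\fz_r)$ tends to infinity with $r$. \qed
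\end{proposition}

In particular, $Z(\fa_r)$ has codimension greater than $n$ for large $r$. Outside
this set, \eqref{inverse} is a left inverse of $S$. Take the union of these open
sets over all charts of $M$, and pull it back to a jet space of order high enough
to carry the coefficients of \eqref{inverse}. Patch the left inverses by a
partition of unity and pass to adjoints, raising the order of the jets once more.
This gives a right inverse of $\cL_f$ over an open set $\cA$ whose complement is
locally contained in an algebraic set of codimension greater than $n$.
Transversality completes the proof of Theorem \ref{thminv}.

\subsection{Local isometric embeddings}
Let $q=s_n+1$. We have to realize a generic metric formally by a map whose jet
avoids $Z(\fa_k)$. The formal part of the argument is a version of the classical
one of Janet and Cartan.

Suppose that $f$ is ordinary at $0\in\R^n$. Let $T$ be a symmetric tensor whose
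entries are homogeneous polynomials of degree $j\ge0$. We claim that there is a
smooth $\ph$ with
\begin{equation}\label{step}
\ph=O(|x|^j),\qquad \cL_f\ph=T+O(|x|^{j+1}).
\end{equation}
Take the tangential part of $\ph$ to be dual to a one-form $X$ with homogeneous
coefficients of degree $j+1$. Take the normal part $\nu$ to have homogeneous
coefficients of degree $j$ in an orthonormal normal frame. The leading term of
$(\cL_f\ph)_{ab}$ is
$$
\pa_aX_b+\pa_bX_a-2\langle\nu,\II_{ab}(0)\rangle .
$$
Pair polynomials in $x$ with polynomials in $\xi=\pa/\pa x$. The transpose of this
linear map in $(X,\nu)$ sends a homogeneous polynomial $h^{ab}(\xi)$ to
$2\,(h^{ab}\xi_a,\,-h^{ab}\II_{ab}(0))$. It is injective because $f$ is ordinary.
This proves \eqref{step}.

For $k\ge2$, let $F_k$ be the manifold of $(k+1)$-jets at $0$ of maps which are
ordinary at $0$, and let $N_k$ be the manifold of $k$-jets at $0$ of Riemannian
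metrics. We draw two conclusions from \eqref{step}.
\begin{enumerate}
\item[(a)] The map $\pi_k:F_k\to N_k$ induced by $f\mapsto g_f$ is a submersion.
\item[(b)] If $f$ is ordinary at $0$ and $g-g_f=O(|x|^{k+1})$, then there is a
smooth $\tilde f$ with the same $k$-jet as $f$ such that $g-g_{\tilde f}$ vanishes
to infinite order at $0$.
\end{enumerate}
For (b), remove the errors of degree $j=k+1,k+2,\dots$ in turn by \eqref{step}, and
apply Borel's lemma. The quadratic term $g_\ph=O(|x|^{2j-2})$ does not interfere,
since $j\ge3$.

Next we check that $\pi_k$ is onto. For $a,b<n$ let $\II_{ab}$ be the function
$y_ay_b$ on $\R^{n-1}$, and put $\II_{an}=\II_{na}=0$ for all $a$. Give the span of
these functions, which has dimension $s_{n-1}$, the $L^2$ inner product of a
Gaussian measure, and embed it isometrically into $\R^{q-n}$. The tensor
$c_{abcd}=\langle\II_{ab},\II_{cd}\rangle$ is totally symmetric. Hence
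$$
f(x)=\bigl(x^a-\tfrac16c_{abcd}\,x^bx^cx^d,\ \ \tfrac12\II_{bc}\,x^bx^c\bigr)
$$
is ordinary at $0$ and induces the Euclidean metric up to $O(|x|^3)$. By (a), the
image of $\pi_2$ contains a neighbourhood of the Euclidean $2$-jet. Every metric
jet can be moved into this neighbourhood by a linear change of coordinates and a
constant rescaling of the metric, and these operations preserve the image. So
$\pi_2$ is onto, and by (b) so is every $\pi_k$.

Let $W_k\subset F_k$ be the open set where the $k$-jet lies outside $Z(\fa_k)$.
Since $\fa$ is invariant under translations of $\R^n$, the complement of $W_k$ has
codimension at least $c_k$. The set $E_k=N_k\setminus\pi_k(W_k)$ is closed and
semialgebraic. Its preimage under the surjective submersion $\pi_k$ misses $W_k$.
So $E_k$ has codimension at least $c_k$ as well.

Finally, let $g$ be a smooth metric with $j^k_0g\notin E_k$. By (b), there is a
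smooth $f$ with $j^k_0f\notin Z(\fa_k)$ such that $g-g_f$ vanishes to infinite order
at $0$. On a small open ball about $0$ the $k$-jets of $f$ avoid $Z(\fa_k)$, so the
Nash--Gromov theorem applies to $f$ on this ball. Let $\chi$ be a compactly
supported function which equals $1$ near $0$, and put
$$
g_\varepsilon=g_f+\chi(x/\varepsilon)\,(g-g_f).
$$
As $\varepsilon\to0$, the difference $g_\varepsilon-g_f$ tends to zero with all
derivatives, and its support stays in a fixed compact subset of the ball. For small
$\varepsilon$, therefore, $g_\varepsilon$ is induced by a smooth map to $\R^q$. Near
$0$ we have $g_\varepsilon=g$, and there this map is an isometric embedding.

\begin{proposition}\label{propemb}
There are closed semialgebraic sets $E_k\subset N_k$, whose codimensions tend to
infinity with $k$, with the following property. If $g$ is a smooth Riemannian metric
near $0\in\R^n$ and $j^k_0g\notin E_k$ for some $k\ge2$, then a neighbourhood of $0$
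admits a smooth isometric embedding into $\R^{s_n+1}$. \qed
\end{proposition}

Choosing $k$ so that $E_k$ has codimension greater than $n$, and applying
transversality, we obtain Theorem \ref{thmemb}.

\end{document}
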